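# Semi-discrete optimal transport in almost the time of one power diagram

Claude

*Autonomous unpublished manuscript*

## Abstract

We compute an $\varepsilon$-close transport plan from an arbitrary density in $\mathbb R^d$ to $n$ points, under squared Euclidean cost, in deterministic time $n^{\lceil d/2\rceil+o(1)}\operatorname{polylog}(1/\varepsilon)$. The density is accessed through an oracle for the mass of a simplex. In the plane this lowers the best known exponent of $n$ from $4$ to $1$. We prove that the exponent $\lceil d/2\rceil$ is optimal in every dimension, even for randomized algorithms.

The method also gives almost-linear algorithms for discrete transport in the plane. They are exact for squared Euclidean cost on integer inputs, and depend polylogarithmically on $1/\varepsilon$ for Euclidean cost.

## 1. Introduction

Fix $d$, and put $K=[0,1]^d$ and $\kappa=\lceil d/2\rceil$. The input is a probability measure $\mu$ on $K$ and *sites* $b_1,\dots,b_n\in K$ with masses $\nu_j$ summing to $1$. Other bounded domains are handled by rescaling.

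A *plan* is a measure $\pi$ on $K\times[n]$ with marginals exactly $\mu$ and $\nu$. Its cost is $\int c(x,b_j)\,d\pi$, and it is *$\varepsilon$-close* if its cost is at most $\mathrm{OPT}+\varepsilon$. We call $c(x,b)=|x-b|^2$ the *quadratic* cost and $c(x,b)=|x-b|$ the *Euclidean* cost.

Throughout, $0<\varepsilon<1/2$ and $L=\log_2(1/\varepsilon)$. Constants may depend on $d$. We use the real RAM, with roots of constant-degree polynomials.

### Previous results

**Semi-discrete transport.** Agarwal, Raghvendra, Shirzadian and Yao [1] compute an $\varepsilon$-close plan in time $n^{O(d)}L$, given a unit-cost oracle for the mass of a constant-complexity region. The best bound I know for arbitrary densities is in their subsequent paper [2]. It is $O(n^4L\log n)$ for quadratic cost in the plane, with a triangle oracle. That algorithm extends to the costs $|x-b|^p$, and to dimension $d$ with exponent $d+2$. For comparison, a generic cutting-plane method [3] on the dual would use about $n$ power-diagram computations and $n^3$ further time.

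**Discrete transport in the plane.** At high accuracy, the best bounds I know are $\tilde O(n^{3/2}L)$ for equal masses [4] and $\tilde O(n^2)$ for general masses [5]. Smaller exponents were known with polynomial dependence on $1/\varepsilon$: $5/4$ for quadratic matching [6], and $1$ for additive quadratic error [7] and for Euclidean cost [1, 8]. See [9, 10] for recent accounts.

### New results

**Theorem 1.** Let $c$ be quadratic and $\mu$ absolutely continuous. Suppose an oracle returns the mass of a simplex in time $Q$. An $\varepsilon$-close plan can be computed deterministically with $O(n^\kappa L^{d+1})$ oracle calls, in total time
$$O(Q\,n^{\kappa}L^{d+1})+n^{\kappa+o(1)}L^{d+4}.$$
The algorithm also returns dual weights whose value is within $\varepsilon$ of the cost of the plan.

**Theorem 2.** For some $C=C(d)$, every randomized algorithm that finds an $n^{-C}$-close plan in this model with probability at least $2/3$ needs $\Omega(n^\kappa)$ oracle calls in the worst case. This holds for densities with values in $[1/2,3/2]$. It holds even if the output may be any measurable rule for splitting each point's mass among the sites.

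**Theorem 3.** An $\varepsilon$-close plan can be computed deterministically within the following bounds.

- **(a)** For quadratic cost and $\mu$ supported on at most $n$ given points, the time is $n^{2-1/\kappa+o(1)}L^{d+4}$. This is almost linear in the plane. If all coordinates are multiples of $1/\Lambda$ and all masses are multiples of $1/U$, for positive integers $\Lambda,U$, an *exactly optimal* plan is found within this bound with $L=\log_2(3U\Lambda^2)$.
- **(b)** For Euclidean cost, $d=2$, and $\mu$ supported on at most $n$ given points, the time is $n^{1+o(1)}L^{O(1)}$.
- **(c)** For Euclidean cost, $d=2$, and absolutely continuous $\mu$, the time is $Q\,n^{2+o(1)}L^{O(1)}$. Here the oracle accepts constant-complexity semialgebraic regions, as in [1].

Our bounds contain a higher power of $L$ than the earlier ones. They are improvements when $L$ is at most a small power of $n$, which includes every inverse polynomial or quasi-polynomial accuracy. We do not treat the other costs allowed in [1], and we do not claim coordinatewise accuracy of the dual weights.

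### Method

The optimal transport cost with respect to the *slacks* of a dual solution equals that solution's distance from optimality. It therefore suffices to know the slacks up to a constant factor: one minimum-cost flow then closes a constant fraction of the gap. We show that, up to a constant factor, all slacks are encoded by a network almost as small as the power diagram.

Several ingredients have known origins. Re-solving with reduced costs is the principle of cost scaling, as in [1, 4]. Our dyadic pieces are a Whitney-type decomposition, akin to Macbeath regions. Our tree is a variant of Clarkson's nearest-neighbour structure [11]. Biclique compression was combined with fast flow algorithms for geometric and bottleneck matching in [12].

## 2. Tools

We use the following published results.

**(F1) Minimum-cost flow** ([13, Theorem 1.1], building on [14]). Consider a network with $m$ arcs, integer demands and capacities bounded by $U$, and integer costs bounded by $C$ in absolute value. An optimal integral flow can be found deterministically in time $m^{1+o(1)}\log U\log C$.

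**(F2) Lower envelopes** [11, 15]. Given $m$ affine functions, one can subdivide $K$ into $O(m^\kappa)$ interior-disjoint simplices, each labelled by a function that is minimal on it, in time $O(m\log m+m^\kappa)$. This is halfspace intersection in $\mathbb R^{d+1}$ followed by bottom-vertex triangulation. Degeneracies are handled by symbolic perturbation.

**(F3) Nets** [16, 17]. Fix a semialgebraic relation between objects and queries, each described by $O(1)$ reals. Given $m\ge1$ objects and $r\ge2$, one can find deterministically, in time $mr^{O(1)}$, a nonempty subset $R$ of size $O(r\log r)$ with the following property. Every query related to no member of $R$ is related to at most $m/r$ objects.

**(F4) Additively weighted Voronoi diagrams** [18]. For $m$ sites in the Euclidean plane, the diagram has $O(m)$ edges and is computable in polynomial time. The edges are arcs of lines or hyperbolas. Each nonempty cell is star-shaped about its site.

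We also use range trees and vertical decompositions of planar arrangements.

## 3. From approximate slacks to high accuracy

This section needs only $0\le c\le d$ on $K\times K$. For weights $y\in\mathbb R^n$ define
$$f_j(x)=c(x,b_j)-y_j,\qquad s_j(x)=f_j(x)-\min_i f_i(x),\qquad D(y)=\sum_j\nu_jy_j+\int\min_i f_i\,d\mu .$$
We call $s_j\ge0$ the *slack*. For every plan $\pi$ and every $z\in\mathbb R^n$,
$$\operatorname{cost}(\pi)-D(y)=\int s_j(x)\,d\pi, \tag{1}$$
$$D(y+z)-D(y)=\sum_j\nu_jz_j+\int\min_j\,(s_j(x)-z_j)\,d\mu. \tag{2}$$
By (1), the *gap* $G(y)=\mathrm{OPT}-D(y)$ is nonnegative.

We keep $y\in[-d,0]^n$ by *normalizing*. First shift $y$ so that its maximum is $0$, which leaves $D$ unchanged. Then raise every entry below $-d$ to $-d$. This does not change $\min_i f_i$ on $K$, so $D$ does not decrease. For normalized weights, $f_j$ and $s_j$ take values in $[0,2d]$ on $K$.

Let $\eta=\Theta(\varepsilon)$ be a power of two, with a sufficiently small implied constant.

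**Definition.** A *sketch* for $y$ consists of:

- a finite partition of $K$, up to a $\mu$-null set, into *pieces* $P$ of known mass;
- a directed network with three layers, pieces $\to$ hubs $\to$ sites, and arc lengths in $[0,A]$.

We require that the shortest-path lengths $\ell(P,j)$ satisfy
$$\ell(P,j)-A\eta\ \le\ s_j(x)\ \le\ A\,\ell(P,j)+A\eta\qquad\text{for all }x\in P,\ j\in[n]. \tag{3}$$
Here $A\ge1$ is a constant depending only on $d$. The *size* of the sketch is its number of arcs.

A nonnegative matrix $\pi(P,j)$ with row sums $\mu(P)$ and column sums $\nu_j$ defines a plan: each point of $P$ sends the fraction $\pi(P,j)/\mu(P)$ of its mass to $b_j$. This is our output format, as in [1].

**Proposition 4.** Suppose a sketch of size at most $m$ can be built for every normalized $y$. Then $O(L)$ sketches and $m^{1+o(1)}L^3$ further time suffice to find $y$ and a plan $\pi$ with $\operatorname{cost}(\pi)\le D(y)+\varepsilon$.

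*Proof.* Start with $y=0$, so that $G(y)\le d$. Each round does the following.

**Flow.** Build a sketch and round its lengths down to multiples of $\eta$. Condition (3) survives after tripling $A$.

Let $\delta=\Theta(\eta/m^2)$ be a power of two. Round the prefix sums of the masses to multiples of $\delta$. This gives probability vectors $\tilde\mu,\tilde\nu$ with entries in $\delta\mathbb Z$, each within $m\delta$ of the original in $\ell_1$.

Use (F1) to find a minimum-cost flow from $\tilde\mu$ to $\tilde\nu$, and let $W$ be its cost. The network is acyclic, so capacity $1$ on every arc is no restriction.

**Potentials.** The uncapacitated residual graph has no negative cycle. Add a root with a zero-length arc to every vertex, and let $p(v)$ be the distance from the root to $v$.

One more call to (F1) computes $p$: send one unit from the root to each vertex, with capacities equal to the number of vertices. A shortest-path tree is feasible, so an optimal flow uses only arcs that are tight for $p$. A search along these arcs recovers $p$.

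We have $|p(v)|=O(m)$. Along any arc of the sketch, $p$ increases by at most the length, with equality if the arc carries flow. Hence
$$p(j)-p(P)\le\ell(P,j),\qquad W=\sum_j\tilde\nu_j\,p(j)-\sum_P\tilde\mu_P\,p(P).$$

**Dual step.** Put $z_j=p(j)$. For $x\in P$, condition (3) gives $s_j(x)-z_j\ge-p(P)-A\eta$ for every $j$. By (2),
$$D(y+z)-D(y)\ \ge\ \sum_j\nu_j\,p(j)-\sum_P\mu(P)\,p(P)-A\eta\ \ge\ W-O(\eta). \tag{4}$$
The last step uses $m\delta\cdot O(m)=O(\eta)$. The next round uses the normalization of $y+z$.

**Plan.** Pair inflow with outflow greedily at each hub. This gives a coupling $\tilde\pi$ of $\tilde\mu$ and $\tilde\nu$ with $O(m)$ nonzero entries and $\sum\tilde\pi(P,j)\ell(P,j)\le W$.

Repair the marginals as in [19]. Scale down each row whose sum exceeds $\mu(P)$, and then each column whose sum exceeds $\nu_j$. This removes mass at most $2m\delta$. Fill the row and column deficits greedily. By (3) and $s_j\le2d$, the resulting plan $\pi$ satisfies
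$$G(y)\ \le\ \operatorname{cost}(\pi)-D(y)=\int s_j\,d\pi\ \le\ AW+O(\eta). \tag{5}$$

**Convergence.** By (4) and (5),
$$G(y+z)\le(1-1/A)\,G(y)+O(\eta).$$
So $G(y)=O(\eta)$ after $O(L)$ rounds. In the following round, (4) gives $W\le G(y)+O(\eta)=O(\eta)$. Then (5) gives $\operatorname{cost}(\pi)-D(y)=O(\eta)$, which is at most $\varepsilon$.

All integers passed to (F1) have $O(L+\log m)$ bits, and rounding is done by binary search. A round therefore takes time $m^{1+o(1)}L^2$. ∎

## 4. Sketches for quadratic cost

Fix a normalized $y$. For quadratic cost, $f_j(x)-|x|^2$ is affine. Thus every difference $f_j-f_i$ is affine, and (F2) applies to any subset of the $f_j$.

### 4.1 Dyadic pieces

Let $\sigma$ be a simplex with vertices $v_0,\dots,v_d$ and barycentric coordinates $\lambda_0,\dots,\lambda_d$. The *type* of $x\in\sigma$ is the vector $t$ in which $t_k=0$ if $\lambda_k(x)<\eta$, and otherwise $t_k$ is the largest power of two not exceeding $\lambda_k(x)$. For an affine function $g$, write $g[t]=\sum_kt_k\,g(v_k)$.

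**Lemma 5.** There are $O(L^d)$ types, and the points of each type form a convex set defined by $O(1)$ linear inequalities. If $g$ is affine, $0\le g\le2d$ on $\sigma$, and $x$ has type $t$, then
$$g[t]\le g(x)\le 2g[t]+O(\eta).$$

*Proof.* Each $t_k$ has $O(L)$ possible values, and each value confines $\lambda_k$ to an interval. Some $\lambda_k$ is at least $1/(d+1)$, which leaves $O(1)$ values for that $t_k$. Finally, $g(x)=\sum_k\lambda_k\,g(v_k)$, where $0\le g(v_k)\le2d$ and $t_k\le\lambda_k\le2t_k+\eta$. ∎

The same pieces work for all such $g$ simultaneously.

### 4.2 An elimination tree

Let $r=2^{\lceil\sqrt{\log_2 n}\rceil}$. We build a tree in which each node $\sigma$ has a list $C_\sigma\subseteq[n]$. The root has list $[n]$. A node with an empty list is a leaf.

Say that site $j$ *conflicts* with a pair $(\tau,i)$, consisting of a simplex and a site, if $f_j(x)<f_i(x)$ for some $x\in\tau$. This is a semialgebraic relation.

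At a node $\sigma$ with $C_\sigma\neq\emptyset$, use (F3) to choose a net $R\subseteq C_\sigma$ for this relation. Use (F2) to subdivide all of $K$ according to $\min_{i\in R}f_i$. Each resulting simplex $\tau$ becomes a child of $\sigma$, and its label $i(\tau)\in R$ is its *leader*. Set
$$C_\tau=\{j\in C_\sigma: j\text{ conflicts with }(\tau,i(\tau))\},\qquad E_\tau=C_\sigma\setminus C_\tau .$$
By definition,
$$f_j-f_{i(\tau)}\ge0\ \text{ on }\tau\qquad\text{for all }j\in E_\tau. \tag{6}$$

The *path* of $x\in K$ is obtained by moving from the root, repeatedly, to the first child containing $x$, until a leaf is reached. We exclude the root from the path.

**Lemma 6.** The number of nodes, the sum $\sum_\tau|E_\tau|$, and the construction time are all at most $n^{\kappa+o(1)}$. The path of a point $x$ and the value $\min_j f_j(x)$ can be computed in time $n^{o(1)}$. Each site $j$ belongs to $E_\tau$ for exactly one $\tau$ on this path, and for that $\tau$,
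$$s_j(x)=s_{i(\tau)}(x)+(f_j-f_{i(\tau)})(x), \tag{7}$$
with both terms nonnegative.

*Proof.* No member of $R$ conflicts with $(\tau,i(\tau))$, so $|C_\tau|\le|C_\sigma|/r$. The depth is therefore at most $h=\lfloor\log_rn\rfloor+1=O(\sqrt{\log n})$.

Each node has at most $\beta=O((r\log r)^\kappa)$ children, and we may take $\beta\ge r$. Hence
$$\sum_\tau|C_{\mathrm{parent}(\tau)}|\le\sum_{k=1}^h\beta^k\frac{n}{r^{k-1}}\le hnr\Big(\frac\beta r\Big)^h\le h\,(nr)^{\kappa}\,\big(O(\log r)\big)^{\kappa h}=n^{\kappa+o(1)}.$$
This sum bounds the number of non-root nodes and $\sum|E_\tau|$. Multiplied by $r^{O(1)}$, it bounds the construction time. A path is found in time $O(h\beta)=n^{o(1)}$.

Along a path the lists decrease from $[n]$ to $\emptyset$, so the sets $E_\tau$ partition $[n]$. By (6), $\min_jf_j(x)$ is then attained by a leader on the path. Equation (7) follows from the definition of the slacks, and its second term is nonnegative by (6). ∎

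**Lemma 7.** For any set $X\subset K$ of $N$ points, there is a three-layer network from $X$ to the sites, with arc lengths in $[0,2d]$, such that
$$\ell(x,j)\le s_j(x)\le2\ell(x,j)+O(\eta).$$
Its size is at most $m=n^{o(1)}(N+n^\kappa L^d)$, and it can be built in time $O(mL)$.

*Proof.* Hubs are pairs $(\tau,t)$, where $\tau$ is a non-root node and $t$ is a type in $\tau$. There are two kinds of arcs.

- For each $x\in X$ and each $\tau$ on its path, join $x$ to $(\tau,t)$, where $t$ is the type of $x$ in $\tau$. The length is $s_{i(\tau)}(x)$.
- Join each hub $(\tau,t)$ so reached to every $j\in E_\tau$. The length is $(f_j-f_{i(\tau)})[t]$.

By Lemma 6 there is exactly one route from $x$ to $j$. Its first arc has the length of the first term of (7). By (6) and Lemma 5, its second arc approximates the second term as required. Lemmas 5 and 6 give the size and time. ∎

### 4.3 Proof of Theorem 1

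Apply (F2) to all $n$ sites. On each of the $O(n^\kappa)$ simplices, every $s_j$ is affine with values in $[0,2d]$. Cut each simplex by type and discard the lower-dimensional parts. This leaves $N=O(n^\kappa L^d)$ pieces. Each can be triangulated into $O(1)$ simplices, so its mass takes $O(1)$ oracle calls.

By Lemma 5, any two points $x,x'$ in one piece satisfy
$$s_j(x)\le2s_j(x')+O(\eta)\qquad\text{for all }j. \tag{8}$$

Choose a point $x_P$ in each piece, apply Lemma 7 to these points, and halve all arc lengths. For $x\in P$, the halved lengths satisfy
$$\ell(P,j)\le\tfrac12s_j(x_P)\le s_j(x)+O(\eta),\qquad s_j(x)\le8\ell(P,j)+O(\eta).$$
So this is a sketch, of size $m=n^{\kappa+o(1)}L^d$.

Proposition 4 now uses $O(NL)=O(n^\kappa L^{d+1})$ oracle calls. The remaining time is $m^{1+o(1)}L^3\le n^{\kappa+o(1)}L^{d+4}$. ∎

### 4.4 Proof of Theorem 3(a)

The pieces are the atoms of $\mu$. Split the sites into $O(n^{1-1/\kappa})$ groups of size $O(n^{1/\kappa})$, and apply Lemma 7 to each group $\Gamma$ separately. Lemma 6 supplies $\min_{j\in\Gamma}f_j(x)$ for every atom and group, and hence the overall minimum.

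In the network for $\Gamma$, add $\min_{j\in\Gamma}f_j(x)-\min_jf_j(x)$ to each arc leaving $x$. The union of the networks is a sketch of size $n^{2-1/\kappa+o(1)}L^d$. Apply Proposition 4.

For the exact statement, take $\varepsilon=1/(3U\Lambda^2)$ and use $\delta=1/U$ in Proposition 4. No masses need rounding or repair, so the entries of the output plan are multiples of $1/U$. Its cost is therefore a multiple of $1/(U\Lambda^2)$. So is $\mathrm{OPT}$, by integrality of the transportation polytope. The two differ by at most $\varepsilon$, so they are equal. ∎

## 5. Euclidean cost in the plane

Now $f_j(x)=|x-b_j|-y_j$. We first adapt the tree.

Given a net $R$, repeatedly delete any site $i$ for which another remaining site $k$ has $y_k-y_i\ge|b_k-b_i|$. In that case $f_k\le f_i$ everywhere, so the lower envelope is unchanged. Each remaining site lies in the interior of its cell.

Clip the diagram of (F4) to $[-1,2]^2$ and join each site to the vertices of its cell. This gives $O(|R|)$ *sectors* of the form
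$$\tau=\{b_i+\lambda\rho_\tau(\theta)e_\theta:\ \theta\in I,\ 0\le\lambda\le1\}.$$
Here $i=i(\tau)$ is the leader, $I$ is an interval, $e_\theta$ is the unit vector at angle $\theta$, and $\rho_\tau>0$ describes a single arc of a line or hyperbola.

Sectors have constant description complexity. Using them in place of simplices, the construction of Section 4.2 and the proof of Lemma 6 apply unchanged, with $\kappa=1$. The next lemma replaces Lemma 5.

**Lemma 8.** Let $X\subset\tau\cap K$ be finite. There is a three-layer network from $X$ to $E_\tau$ with
$$\ell(x,j)\le(f_j-f_{i(\tau)})(x)\le O(\ell(x,j)+\eta).$$
Its arc lengths are nonnegative and $O(1)$. Its size and construction time are $(|X|+|E_\tau|)\,(L\log(|X|+2))^{O(1)}$.

*Proof.* Put the origin at $b_{i(\tau)}$. Give each point $x=(x',x'')=\rho e_\theta$ the five coordinates $(x',x'',\rho,\theta,\lambda)$, where $\lambda=\rho/\rho_\tau(\theta)$. For $x=0$ choose any $\theta\in I$. The algorithm only needs to compare angles.

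Fix $j\in E_\tau$, and write $b=(b',b'')$ for its site and $w=y_j-y_{i(\tau)}$. We must approximate
$$g(x)=|x-b|-\rho-w,$$
which is nonnegative on $\tau$. From $g(0)\ge0$ we get $w\le|b|$. If $w<-|b|$, then $g$ is the positive constant $-|b|-w$ plus the nonnegative function $|x-b|-\rho+|b|$. The constant can be added to any estimate, so we may assume $|w|\le|b|$.

*Case 1: $\rho+w\le0$.* Then $g(x)=|x-b|+|\rho+w|$.

*Case 2: $\rho+w>0$.* Put
$$H(x)=|x-b|^2-(\rho+w)^2=|b|^2-w^2-2\rho\,(\langle e_\theta,b\rangle+w).$$
We have $g(x)=H(x)/(|x-b|+\rho+w)$ and $0<\rho+w\le|x-b|$. Therefore
$$\frac{H(x)}{2|x-b|}\le g(x)\le\frac{H(x)}{|x-b|},\qquad g(x)\le|x-b|. \tag{9}$$
The function $H$ is affine along each ray. So, with $\hat x=\rho_\tau(\theta)e_\theta$,
$$H(x)=(1-\lambda)H(0)+\lambda H(\hat x). \tag{10}$$
Both terms are nonnegative. Indeed, $H(0)=|b|^2-w^2\ge0$, and $g(\hat x)\ge0$ gives $|\hat x-b|\ge\rho_\tau(\theta)+w>0$.

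*Boxes.* For a real $u$, let $[u]=0$ if $u<\eta^2$, and otherwise let $[u]$ be the largest power of two not exceeding $u$. Classify points by their case and by the values of $[\cdot]$ on
$$|x'-b'|,\quad|x''-b''|,\quad|\rho+w|,\quad\lambda,\quad1-\lambda,\quad H(\hat x).$$
Each of these quantities is $O(1)$ and depends on just one of the five coordinates. Each value of $[\cdot]$ is taken on $O(1)$ intervals of that coordinate. For $H(\hat x)$ this holds because it is a constant-complexity semialgebraic function of $e_\theta$. The classification is thus constant on each of $O(L^5)$ disjoint boxes in $\mathbb R^5$.

On a box, let $q=\max([\,|x'-b'|\,],[\,|x''-b''|\,])$. If $q>0$ then $q\le|x-b|\le3q$, and if $q=0$ then $|x-b|\le2\eta^2$. Define
$$a=\begin{cases}q+[\,|\rho+w|\,]&\text{in Case 1},\\ 0&\text{in Case 2 with }q<\eta,\\ \big([1-\lambda]\,H(0)+[\lambda]\,[H(\hat x)]\big)/(6q)&\text{in Case 2 with }q\ge\eta.\end{cases}$$
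By (10), the numerator $\tilde H$ in the last line satisfies $\tilde H\le H(x)\le4\tilde H+O(\eta^2)$. Together with (9), this shows that in all cases
$$a\le g(x)\le24a+O(\eta).$$

*Network.* Build a five-dimensional range tree on $X$. Its canonical subsets have total size $O(|X|\log^5(|X|+2))$, and the points in any box form a union of $O(\log^5(|X|+2))$ of them. Make each nonempty canonical subset a hub, with zero-length arcs from its members. For each $j$ and each of its boxes, join the corresponding hubs to $j$ with length $a$. ∎

**Proof of Theorem 3(b).** Let $X$ be any set of $N$ points in $K$. For each non-root node $\tau$, apply Lemma 8 to the points whose path contains $\tau$, and add $s_{i(\tau)}(x)$ to the arcs leaving $x$. By (7), the union of these networks satisfies
$$\ell(x,j)\le s_j(x)\le O(\ell(x,j)+\eta).$$
Its size and construction time are
$$(N+n)\,n^{o(1)}\,(L\log(N+2))^{O(1)}. \tag{11}$$
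Take $X$ to be the support of $\mu$ and apply Proposition 4. ∎

**Proof of Theorem 3(c).** Consider two families of differences:

- $f_j-f_{i(\tau)}$ for $j\in E_\tau$;
- $f_{i(\tau)}-f_{i(\tau')}$ for non-root nodes $\tau,\tau'$, one an ancestor of the other.

There are $n^{1+o(1)}$ such differences, each less than $4$ in absolute value. For each difference $g$ and each power of two $t\in[\eta,4]$, draw the boundary of $\{g\ge t\}$. Also draw the boundaries of all sectors in the tree.

This gives $n^{1+o(1)}L$ arcs of constant degree. A sweep computes the vertical decomposition of their arrangement in $K$, in time $O(N\log N)$ and with at most $N=n^{2+o(1)}L^2$ open cells of constant complexity. These cells are the pieces.

All points of a piece have the same path. On a piece, each listed difference either stays below $\eta$ or stays in one interval $[t,2t)$. Moreover,
$$s_{i(\tau)}=\max_{\tau'\text{ on the path}}\big(f_{i(\tau)}-f_{i(\tau')}\big).$$
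Hence (7) implies (8).

As in Section 4.3, choose one point per piece, build the network of size (11), and halve its lengths. The result is a sketch of size $n^{2+o(1)}L^{O(1)}$. Apply Proposition 4. ∎

## 6. Proof of Theorem 2

We hide a small signed perturbation at one of $\Theta(n^\kappa)$ faces of a power diagram. It changes the mass of a cell, but a given simplex is likely to detect it at only $O(1)$ of the faces.

In this section, "poly" denotes a bound $n^{O(1)}$ that does not depend on the parameter $\omega$ introduced below. A rational number is *short* if its numerator and denominator are at most poly. We work in a cube $[-M,M]^d$ with $M=\mathrm{poly}$. Rescaling to $K$ changes only the constant $C$.

### The sites

For $a\in[n]$ let $b_a=(a,a^2,\dots,a^{2\kappa-1})$, padded with a zero if $d$ is even. With weights $y_a=|b_a|^2-2a^{2\kappa}$ we have
$$f_a(x)=|x|^2+2g_a(x),\qquad g_a(x)=a^{2\kappa}-\langle x,b_a\rangle .$$

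Define a family $\mathcal F$ of $\Theta(n^\kappa)$ subsets of $[n]$, with associated polynomials:

- If $\kappa\ge2$, take all $\kappa$-subsets $S$, and put $q_S(t)=\prod_{a\in S}(t-a)^2$.
- If $\kappa=1$, take the pairs $S=\{a,a+1\}$, and put $q_S(t)=(t-a)(t-a-1)$.

Each $q_S$ is monic of degree $2\kappa$, vanishes on $S$, and is at least $1$ at all other integers. Its coefficients give a short integer point $x_S$ with $g_a(x_S)=q_S(a)-q_S(0)$ for all $a$. So $x_S$ lies on the flat $F_S$ where the $g_a$ with $a\in S$ are equal, and every other $g_a$ is larger at $x_S$ by at least $1$.

We need three properties.

**(U) Uniqueness.** *A nonzero affine function has at most one representation $\sum\alpha_ag_a$ with $\sum\alpha_a=0$ and with the support of $\alpha$ contained in a member of $\mathcal F$.*

For $\kappa\ge2$, the difference $\gamma$ of two representations has at most $2\kappa$ nonzero entries and satisfies $\sum_a\gamma_aa^e=0$ for $0\le e<2\kappa$. So $\gamma=0$ by the Vandermonde determinant. For $\kappa=1$, use $g_{a+1}-g_a=2a+1-x_1$.

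**(E) Directions.** *For each $a\in S$ there is a short vector $e_{S,a}$ such that translation by $e_{S,a}$ changes $\sum_{a'\in S}\alpha_{a'}g_{a'}$ by exactly $\alpha_a$ whenever $\sum\alpha_{a'}=0$.*

This follows from Cramer's rule, because the $b_a$ with $a\in S$ are affinely independent.

**(G) Generic points.** *There are short points $p_S\in F_S$ such that $g_{a'}(p_S)\ge g_a(p_S)+1/2$ for $a\in S$ and $a'\notin S$. They can be chosen so that, if $p_S$ lies in the affine hull of at most $d+1$ points $p_{S'}$ with $S'\ne S$, then all of $F_S$ lies in that hull.*

Choose each $p_S$ independently and uniformly from a short rational grid in $F_S$, with $Z$ points per direction. Take the grid close enough to $x_S$ for the inequality to hold. A proper subflat contains at most a $1/Z$ fraction of the grid. There are only poly conditions, so a union bound succeeds with $Z=\mathrm{poly}$.

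Take $M$ so that the cube contains the sites and the unit balls around all $p_S$. Let $\mu_0$ be the uniform probability measure on the cube. Let $V_a$ be the cell where $g_a$ is minimal, and set $\nu_a=\mu_0(V_a)$. Sending $V_a$ to $b_a$ has zero slack, so $\mathrm{OPT}=D(y)$ for $\mu_0$.

### The perturbation

Let $\omega=n^{-C_1}$ for a sufficiently large constant $C_1$. Fix $P=\mathrm{poly}$ so that a displacement of length $2\omega/P$ changes each $g_a-g_{a'}$ by at most $\omega/2$. We may assume $\omega^2\le\omega/P$.

Choose $S\in\mathcal F$ uniformly, and let $a_0=\min S$. Independently choose $\xi$ uniformly in the ball of radius $\omega/P$ about the origin. For $J\subseteq S$, let $B_J$ be the ball of radius $\omega^2$ centred at
$$z_J=p_S+\xi+\omega\,e_{S,a_0}+2\omega\sum_{a\in J}e_{S,a}.$$
All these balls lie within distance $P'\omega$ of $p_S$, for some $P'=\mathrm{poly}$. Put
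$$\psi=2^{-|S|-1}\sum_{J\subseteq S}(-1)^{|J|}\mathbf 1_{B_J},\qquad \mu=(1+\psi)\mu_0 .$$
Then $|\psi|\le1/2$ and $\int\psi\,d\mu_0=0$, so $\mu$ is an admissible input.

An output is a *rule*: measurable functions $k_a\ge0$ with $\sum_ak_a=1$, where $k_a(x)$ is the fraction of the mass at $x$ sent to $b_a$.

**Claim 9.** For a sufficiently large constant $C$ and $\varepsilon=n^{-C}$, no rule gives both an $\varepsilon$-close plan for $\mu_0$ and a plan for $\mu$.

*Proof.* Sites outside $S$ have slack at least $1/2$ on all the balls. At $z_J-\xi$, up to a common additive term:

- $g_{a_0}$ equals $3\omega$ if $a_0\in J$, and $\omega$ otherwise;
- each other $g_a$ with $a\in S$ equals $2\omega$ if $a\in J$, and $0$ otherwise.

If $J=S\setminus\{a_0\}$, then $B_J\subset V_{a_0}$, and every other site has slack at least $\omega$ on $B_J$. For every other $J$, the site $a_0$ has slack at least $\omega$ on $B_J$. Therefore
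$$\sum_ak_as_a\ge\omega\,|k_{a_0}-\mathbf 1_{V_{a_0}}|\quad\text{on all the balls}.$$

Let $v=\mu_0(B_J)\ge n^{-O(1)}$. If the rule is $\varepsilon$-close for $\mu_0$, then (1) gives
$$\Big|\int\psi\,(k_{a_0}-\mathbf 1_{V_{a_0}})\,d\mu_0\Big|\le\frac\varepsilon\omega,\qquad\text{whereas}\qquad\Big|\int\psi\,\mathbf 1_{V_{a_0}}\,d\mu_0\Big|=2^{-|S|-1}v .$$
For large $C$ it follows that $\int\psi\,k_{a_0}\,d\mu_0\ne0$. So under $\mu$, site $a_0$ does not receive mass $\nu_{a_0}$. ∎

**Claim 10.** For every fixed simplex $T$, $\Pr[\mu(T)\ne\mu_0(T)]=O(1/|\mathcal F|)$.

*Proof.* We may assume that $T$ is full-dimensional. Consider one facet, and let $\phi$ be an affine function with unit gradient that vanishes on it.

Call $S$ *near* if $|\phi(p_S)|\le P'\omega$. Among the near sets, choose a maximal subfamily whose points $p_S$ are affinely independent, and call its members *exceptional*. There are at most $d+1$ of them. Let $Y$ be the affine hull of their points. By (G), every other near set $S$ has $F_S\subseteq Y$.

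By Cramer's rule, some affine function with coefficients at most $\mathrm{poly}\cdot\omega$ agrees with $\phi$ at the exceptional points. Subtracting it from $\phi$ gives an affine function $\phi'$ that vanishes on $Y$ and satisfies
$$|\nabla\phi-\nabla\phi'|\le\mathrm{poly}\cdot\omega<1.$$
In particular $\phi'\ne0$.

Let $S$ be near and not exceptional. Since $\phi'$ vanishes on $F_S$, we can write $\phi'=\sum_{a\in S}\alpha_ag_a$ with $\sum\alpha_a=0$. By (U), the vector $\alpha$ does not depend on $S$. Let $U_\phi$ be its support, or the empty set if there is no such $S$. Then $|U_\phi|=O(1)$, and by (E),
$$|\langle\nabla\phi,e_{S,a}\rangle|\le\mathrm{poly}\cdot\omega\qquad\text{for }a\in S\setminus U_\phi. \tag{12}$$

Now consider all $d+1$ facets. Only $O(1)$ members of $\mathcal F$ are exceptional for some facet or are contained in $\bigcup_\phi U_\phi$. Condition on any other $S$, and fix $a\in S\setminus\bigcup_\phi U_\phi$. Pair $B_J$ with $B_{J\cup\{a\}}$ for each $J\not\ni a$. Paired balls have equal volume and opposite signs in $\psi$.

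If $S$ is not near for $\phi$, then $\phi$ has constant sign on all the balls. If it is near, then by (12), $\phi$ varies by at most $\mathrm{poly}\cdot\omega^2$ on the union of a pair. Its sign there is constant unless $|\phi(z_J)|\le\mathrm{poly}\cdot\omega^2$. This confines $\xi$ to a slab of width $\mathrm{poly}\cdot\omega^2$, an event of probability at most $\mathrm{poly}\cdot\omega$.

Outside these $O(1)$ events, each pair lies wholly inside or wholly outside $T$. The contributions then cancel, and $\mu(T)=\mu_0(T)$. Choosing $C_1$ so that $\mathrm{poly}\cdot\omega\le1/|\mathcal F|$ proves the claim. ∎

Finally, suppose an algorithm makes at most $c_0n^\kappa$ queries, for a small constant $c_0>0$. Fix its random bits and run it on $\mu_0$. By Claim 10 and a union bound, with probability at least $9/10$ over $\mu$, all its queries have the same answers under $\mu$. In that case it outputs the same rule on both inputs.

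The algorithm succeeds on $\mu_0$ with probability at least $2/3$. By Claim 9, it therefore fails on the random input $\mu$ with probability at least $\frac23\cdot\frac9{10}>\frac13$. This contradicts its success guarantee and proves Theorem 2. ∎
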